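\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\bom}{\overline{\Omega}}
\newcommand{\io}{\int_\Omega}
\newcommand{\ls}{\lesssim}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\allowdisplaybreaks

\begin{document}
\title{Infinite-time blow-up of radial solutions to the\\
higher-dimensional fully parabolic Keller--Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}
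\maketitle

\begin{abstract}
\noindent
Radial solutions of the Neumann problem for
\begin{align*}
 u_t&=\Delta u-\na\cdot(u\na v),\\
 v_t&=\Delta v-v+u
\end{align*}
in a ball of $\R^n$, $n\ge3$, are known to blow up in finite time at every mass level. It is shown that blow-up in infinite time, in contrast, requires the mass to belong to a sequence $0<M_1<M_2<\dots\to\infty$, namely that of the masses of singular steady states. At any other mass, all global radial solutions are bounded. The proof rests on a localized energy inequality whose flux terms are estimated by one-dimensional smoothing on annuli.

For $n\ge11$ the condition on the mass is shown to be sharp: every singular steady state is the large time limit of a classical solution whose maximum grows exponentially.
\end{abstract}

\section{Introduction}
A solution of a chemotaxis system can become unbounded in two ways. It may cease to exist at a finite time, or it may remain smooth forever and concentrate only as $t\to\infty$. Arguments based on a Lyapunov functional often detect unboundedness without telling these apart, and the second possibility is much less understood than the first.

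We study it for the classical Keller--Segel system \cite{KS},
\begin{equation}\label{0}
 \left\{\begin{array}{ll}
 u_t=\Delta u-\na\cdot(u\na v), & x\in\Om,\ t>0,\\[1mm]
 v_t=\Delta v-v+u, & x\in\Om,\ t>0,\\[1mm]
 \frac{\pa u}{\pa\nu}=\frac{\pa v}{\pa\nu}=0, & x\in\pa\Om,\ t>0,\\[1mm]
 u(x,0)=u_0(x),\quad v(x,0)=v_0(x),\qquad & x\in\Om,
 \end{array}\right.
\end{equation}
whose solutions conserve the mass $\io u$ and satisfy $\F'=-\D$, where
\begin{equation}\label{energy}
 \F:=\io\Big(u\ln u-uv+\frac12|\na v|^2+\frac12v^2\Big),\qquad
 \D:=\io\Big(v_t^2+u|\na(\ln u-v)|^2\Big).
\end{equation}
In balls of dimension $n\ge3$, Winkler found unbounded radial solutions of arbitrary mass \cite{Win10}, and later proved that finite-time blow-up occurs at each mass \cite{Win13}. Mizoguchi \cite{Miz} for $n\le4$, and Lin and Zhang \cite{LZ} for all $n\ge3$, showed that radial solutions blow up in finite time if their energy lies below that of all stationary states of the same mass. According to \cite[Lemma 3.3]{LZ}, a global radial solution approaches a possibly singular stationary state in $L^1(\Om)\times W^{1,2}(\Om)$ along some sequence of times. This does not decide whether the solution is bounded, even when the limit is smooth: a peak of width $\eps$ and height $\eps^{-2}$ carries a mass of order $\eps^{n-2}$ only, and is invisible in this topology.

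More is known for related models. In the planar parabolic-elliptic system, infinite-time blow-up entails a quantization of mass \cite{SS}. For the parabolic-elliptic system with $0=\Delta v+u$ in $\R^n$, global unbounded solutions exist when $n\ge11$ \cite{Sen}, and in fact when $n\ge10$ \cite{CW}; optimal conditions on data below the singular equilibrium $2(n-2)|x|^{-2}$ are given in \cite{NS}. These higher-dimensional results use a reduction to a scalar equation with a comparison principle, which is not available for \eqref{0}. Fully parabolic examples are known after modification of the first equation, for instance with quasilinear coefficients \cite{CS} or signal-dependent motility \cite{FS}. For \eqref{0} itself in a ball with $n\ge3$, we know of neither an example of infinite-time blow-up nor a mass at which it has been excluded.

\medskip\noindent
{\bf The role of singular steady states. Main results.}\quad
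Throughout, $\Om=B_R\subset\R^n$ with $R>0$ and $n\ge3$, where $B_r:=B_r(0)$, and
\begin{equation}\label{init}
 u_0\in C^0(\bom)\mbox{ and }v_0\in W^{1,\infty}(\Om)\mbox{ are nonnegative and radial, with }u_0\not\equiv0.
\end{equation}
By a \emph{singular steady state} we mean a pair $(U,V)$ of functions of $r=|x|$, of class $C^2((0,R])$, which for some $\lambda>0$ satisfies
\begin{equation}\label{stat}
 U=\lambda e^V,\qquad \Delta V-V+U=0\quad\mbox{for }0<r\le R,\qquad V_r(R)=0,
\end{equation}
as well as $r^2U(r)\to2(n-2)$ as $r\to0$. Bonheure, Casteras and F\"oldes \cite{BCF} proved that there are infinitely many of these in each ball. Let
\[
 \M:=\Big\{\io U\ \Big|\ (U,V)\mbox{ is a singular steady state}\Big\}.
\]
Our first result confines infinite-time blow-up to this set of masses.

\begin{theo}\label{theo1}
Let $n\ge3$ and $R>0$. Then $\M=\{M_1,M_2,\dots\}$ with $0<M_1<M_2<\dots$ and $M_j\to\infty$. If \eqref{init} holds and the solution of \eqref{0} is global and such that $u$ is unbounded, then there are a singular steady state $(U,V)$ and times $t_k\to\infty$ with
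\[
 (u(\cdot,t_k),v(\cdot,t_k))\to(U,V)\qquad\mbox{in }L^1(\Om)\times L^2(\Om).
\]
In particular, if $\io u_0\notin\M$, then either the solution blows up in finite time, or it is global with $\sup_{t>0}\|u(\cdot,t)\|_{L^\infty(\Om)}<\infty$.
\end{theo}

Bounded global solutions converge to a single equilibrium \cite{FLP}. For masses outside $\M$, and thus for all small masses, finite-time blow-up and convergence to a smooth steady state are therefore the only types of radial behaviour.

In high dimensions, each of the exceptional masses does support infinite-time blow-up.

\begin{theo}\label{theo2}
Let $n\ge11$ and $R>0$, and let $(U,V)$ be any singular steady state. Then there are data fulfilling \eqref{init} and $\io u_0=\io U$, and constants $\kappa>0$ and $C>0$, such that the solution of \eqref{0} is global, satisfies
\begin{equation}\label{rate}
 \frac{1}{C(e^{-\kappa t}+|x|)^2}\le u(x,t)\le\frac{C}{(e^{-\kappa t}+|x|)^2}
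 \qquad\mbox{for all }x\in\Om\mbox{ and }t\ge0,
\end{equation}
and converges to $(U,V)$ in $C^1_{loc}(\bom\setminus\{0\})$ as $t\to\infty$. Consequently, for $n\ge11$ a global unbounded radial solution of mass $M$ exists if and only if $M\in\M$.
\end{theo}

For $3\le n\le10$, we do not decide whether infinite-time blow-up occurs at the masses in $\M$.

The main step toward Theorem \ref{theo1} is a regularity criterion for global solutions (Corollary \ref{cor:reg}): smallness of a scale-invariant quantity at one radius propagates to all smaller radii. In proving it we localize \eqref{energy}, and estimate the resulting flux terms by the one-dimensional smoothing technique of Lankeit and Winkler \cite{LW}, applied at every scale. Theorem \ref{theo2} is obtained by gluing a shrinking smooth core into the singular state (Section \ref{sect6}). Neither part uses comparison or intersection arguments for the evolution problem.

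\section{Local solvability and a Pohozaev-type inequality}
We begin with standard facts, for which we refer to \cite[Sections 2 and 3]{Win13}.

\begin{lem}\label{lem:loc}
Assume \eqref{init}. Then \eqref{0} has a unique maximally extended classical solution on some interval $(0,T_{max})$. It is radial and positive for $t>0$, and $u$ is unbounded if $T_{max}<\infty$. Moreover, $\io u=\io u_0$, the norm $\|v(\cdot,t)\|_{W^{1,1}(\Om)}$ is bounded on $(0,T_{max})$, and $\F'=-\D$.
\end{lem}

Global existence will enter through the following known consequence (cf.\ \cite[Lemma 3.1]{LZ}).

\begin{lem}\label{lem:diss}
If $T_{max}=\infty$, then $\int_1^\infty\D(t)dt<\infty$.
\end{lem}
\begin{proof}
By \cite[Corollary 3.3 and Theorem 5.1]{Win13}, there are $C>0$ and $\vartheta\in(0,1)$ with $\F\ge-C(1+\D^\vartheta)$ for $t\ge1$. If $\F$ ever fell below $-2C$, then $-\F'\ge(-\F/2C)^{1/\vartheta}$ would force $\F$ to diverge in finite time. Hence $\F$ is bounded from below.
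\end{proof}

Up to the end of Section \ref{sect5}, the symbol $\ls$ indicates an inequality up to a factor depending only on $n$, and $\omega_n:=|\pa B_1|$. The next two lemmas involve no time dependence. Given radial $C^2$ functions $u>0$ and $w$ on a closed ball centered at the origin, we put
\begin{equation}\label{defs}
\begin{gathered}
 f:=\Delta w+u,\qquad g:=\sqrt u\,(\ln u-w)_r,\\
 m(r):=\int_{B_r}u,\qquad K(r):=\int_{B_r}(f^2+g^2),\qquad j(r):=\int_{B_r}u\,x\cdot\na w,
\end{gathered}
\end{equation}
so that
\begin{equation}\label{gauss}
 \omega_nr^{n-1}w_r(r)=-m(r)+\int_{B_r}f.
\end{equation}
The first lemma follows from a moment identity that is also used in \cite{Miz,LZ}.

\begin{lem}\label{lem:poh}
In this situation,
\begin{equation}\label{poh}
 r^nu(r)+r^nw_r^2(r)+\int_{B_r}|\na w|^2+|j(r)|\ls m(r)+r^2K(r)
\end{equation}
and
\begin{equation}\label{morrey}
 m(r)\ls r^{n-2}+r^2K(r).
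\end{equation}
\end{lem}
\begin{proof}
We compute $j$ once from $uw_r=u_r-\sqrt u g$ and once from $u=f-\Delta w$:
\begin{align*}
 j(r)&=\omega_nr^nu(r)-nm(r)-\int_{B_r}|x|\sqrt ug\\
 &=-\frac{\omega_n}2r^nw_r^2(r)-\frac{n-2}2\int_{B_r}|\na w|^2+\int_{B_r}|x|fw_r.
\end{align*}
As $n>2$, Young's inequality gives \eqref{poh}. Then \eqref{gauss} shows that $m\ls r^{\frac{n-2}2}(m+r^2K)^{\frac12}$, which implies \eqref{morrey}.
\end{proof}

When the mass is small, \eqref{morrey} still allows all of it to lie in a small ball. We need an estimate that is linear in the data and thereby excludes this.

\begin{lem}\label{lem:nc}
There is $\beta=\beta(n)\in(0,1)$ such that if $u$ and $w$ are defined on $\overline B_1$, then
\[
 m(r)\ls r^\beta A\quad\mbox{for all }r\in(0,1],\qquad\mbox{where }A:=m(1)+K(1).
\]
\end{lem}
\begin{proof}
Let $\eps:=A^{1/(n-2)}$. If $\eps\ge\frac12$, then \eqref{morrey} yields $m(r)\ls rA$. Suppose that $\eps<\frac12$, and let $b\in(0,\frac1n]$. For $\eps^{1+b}\le r\le1$ we have $Ar^{4-n}\le\eps$, so that by \eqref{gauss} and \eqref{morrey},
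\[
 r|w_r|\ls r^{2-n}m(r)+(Ar^{4-n})^{\frac12}\ls\min\big\{1,(\eps/r)^{n-2}\big\}+\sqrt\eps.
\]
For $s\in[\eps^{1+b},\eps]$, the oscillation of $w$ over $[s,1]$ is hence at most $c_1+c_1\ln\frac\eps s$, where $c_1=c_1(n)>0$. Now Hardy's inequality
\[
 \int_{B_1\setminus B_s}\frac{Z^2}{|x|^2}\ls\int_{B_1\setminus B_s}\big(Z_r^2+Z^2\big)
\]
holds uniformly for $s\le\frac12$, because in the integration by parts proving it the term at $r=s$ has a favourable sign. We apply it to $Z:=\sqrt ue^{-w/2}$, for which $Z_r=\frac12ge^{-w/2}$, and obtain
\begin{equation}\label{nc1}
 m(r)-m(s)\ls r^2(\eps/s)^{c_1}A\qquad\mbox{for }s\le r\le1.
\end{equation}
Fix $b:=\min\{\frac1n,\frac1{c_1}\}$. By \eqref{morrey}, $m(\eps^{1+b})\ls\eps^bA$, whence \eqref{nc1} with $s=\eps^{1+b}$ and $r=\eps$ gives $m(\eps)\ls\eps^bA$. This proves the claim with $\beta:=\frac b2$ for $\eps^2\le r\le\eps$, and by \eqref{nc1} with $s=\eps$ also for $r\ge\eps$. For $r\le\eps^2$ it follows from \eqref{morrey}, since then $r^{n-2}\le r^{\frac{n-2}2}A$.
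\end{proof}

\section{Local estimates outside the origin}
On annuli, radial solutions behave like solutions of a one-dimensional problem, for which $L^1$ bounds suffice to ensure regularity. The first step in the following proof is the cut-off argument of \cite[Lemma 3.1]{LW}.

\begin{lem}\label{lem:1d}
Let $I'\Subset I$ be bounded open intervals, let $0<\delta\le L$, and let $\|b\|_{L^\infty(I)}\le L$. Suppose that $u\ge0$ and $w$ belong to $C^{2,1}(I\times[-1,0])$ and satisfy
\[
 u_t=(u_r-uw_r)_r+b(u_r-uw_r),\qquad w_t=w_{rr}+bw_r+k
\]
almost everywhere, with $\int_I(u+|w|+|w_r|+|k|)\le\delta$ for all $t$. Then
\[
 \|u(\cdot,0)\|_{L^\infty(I')}+\|w(\cdot,0)\|_{W^{1,4}(I')}\le C(I,I',L)\,\delta.
\]
\end{lem}
\begin{proof}
Let $\chi$ be a smooth cut-off function which vanishes near the parabolic boundary and equals $1$ near $\overline{I'}\times\{0\}$. Then $\|(\chi w)_t-(\chi w)_{rr}\|_{L^1(\R)}\le C\delta$ for all $t$. The spatial derivative of the one-dimensional heat kernel has $L^4$ norm $Ct^{-7/8}$, so that $\|(\chi w)_r\|_{L^4(\R)}\le C\delta$ for all $t$.

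Next, $\tilde u:=ue^{\int b}$ solves $\tilde u_t=(\tilde u_r-(b+w_r)\tilde u)_r$, with a drift that is bounded in $L^\infty_tL^4_r$ where $\chi=1$. The local boundedness theorem for such linear equations \cite{AS} estimates $\sup\tilde u$ on a cylinder by the $L^2$ norm, and hence through the usual interpolation by the $L^1$ norm, of $\tilde u$ on a larger one.
\end{proof}

In particular, singularities can only form at the origin.

\begin{cor}\label{cor:out}
If $T_{max}=\infty$ and $s\in(0,R)$, then $u$ is bounded in $(\Om\setminus B_s)\times(0,\infty)$.
\end{cor}
\begin{proof}
Extend $u$ and $v$ evenly, and $b(r):=\frac{n-1}r$ oddly, across $r=R$, and use Lemmas \ref{lem:loc} and \ref{lem:1d}.
\end{proof}

Near the origin we measure the size of a solution by
\[
 \Phi(r,t):=r^{2-n}\int_{B_{3r}}(u+v)(\cdot,t)+r^{-n}\inf_{c\in\R}\int_{B_{3r}}|v(\cdot,t)-c|,\qquad 0<r\le\tfrac R3.
\]
We shall work under the hypothesis that for some $T\ge1$, $\delta\in(0,1]$ and $r\le\min\{1,\frac R3\}$,
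\begin{equation}\label{H}
 T_{max}=\infty\qquad\mbox{and}\qquad\Phi(r,t)\le\delta\quad\mbox{for all }t\ge T.
\end{equation}
The \emph{rescaled solution} consists of $r^2u(rx,T+r^2t)$ and $v(rx,T+r^2t)$. In Lemmas \ref{lem:ann} and \ref{lem:en} and in the proof of Lemma \ref{lem:decay} we denote it by $(u,v)$ again. With $\alpha:=r^2$ it satisfies
\[
 u_t=\Delta u-\na\cdot(u\na v),\qquad v_t=\Delta v-\alpha v+u,\qquad
 \int_{B_3}(u+\alpha v)+\inf_c\int_{B_3}|v-c|\le\delta
\]
for $t\ge0$. We fix a nonnegative $\chi_0\in C_0^\infty(B_1)$ with integral $1$, and set
\[
 c(t):=\int\chi_0v(\cdot,t),\qquad w:=v-c(t).
\]

\begin{lem}\label{lem:ann}
Assume \eqref{H}. Then for all $t\ge2$ the rescaled solution fulfils
\[
 \alpha c+|c'|+\|w\|_{W^{1,1}(B_2)}+\|u\|_{L^\infty(B_2\setminus B_1)}+\|w\|_{L^\infty(B_2\setminus B_1)}+\|\na w\|_{L^2(B_2\setminus B_1)}\ls\delta.
\]
\end{lem}
\begin{proof}
Clearly $0\le\alpha c\ls\delta$ and $\|w\|_{L^1(B_3)}\ls\delta$. Since $c'=\int w\Delta\chi_0+\int(u-\alpha v)\chi_0$, also $|c'|\ls\delta$. Thus $k:=w_t-\Delta w=u-\alpha v-c'$ satisfies $\|k\|_{L^1(B_3)}\ls\delta$. On $B_3\times(t-1,t)$ we split $w$ into the heat potential of $k{\bf 1}_{B_3}$ and a caloric function, and find that $\|\na w\|_{L^1(B_{5/2})}\ls\delta$ for $t\ge1$. It remains to apply Lemma \ref{lem:1d} with $I=(\frac12,\frac52)$ and $I'=(1,2)$.
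\end{proof}

\section{Local energy analysis}
The localized energy has no evident lower bound. As in the work of Giga and Kohn \cite{GK} on the semilinear heat equation, such a bound will come from the fact that the solution continues to exist.

\begin{lem}\label{lem:en}
There is $r_\star=r_\star(n)>0$ such that if \eqref{H} holds with $r\le r_\star$, then for each $\phi\in C_0^\infty(B_1)$ the rescaled solution satisfies
\begin{equation}\label{drift}
 \int_t^{t+2}\Big|\int_{B_1}u\na v\cdot\na\phi\Big|\le C(n,\phi)\,\delta^{1+\frac\beta{2n}}\qquad\mbox{for all }t\ge3.
\end{equation}
\end{lem}
\begin{proof}
We use the notation \eqref{defs}, in which now $f=v_t+\alpha c+\alpha w$. Fix a radial $\eta\in C_0^\infty(B_2)$ with $0\le\eta\le1$ and $\eta=1$ in $B_1$. For $t\ge2$ let
\begin{gather*}
 E:=\int\eta^2\Big(u\ln\frac u\delta-u-uw+\frac12|\na w|^2+\alpha cw+\frac\alpha2w^2\Big),\\
 D:=\int\eta^2(v_t^2+g^2),\qquad P:=1+\frac D\delta.
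\end{gather*}

\emph{Step 1: The energy inequality.} With $z:=\ln\frac u\delta-w$ we have $u_t=\na\cdot(u\na z)$, and integrating by parts we find
\[
 E'=-D+c'\int\eta^2(v_t+\alpha w)-2\int\eta\eta_r\sqrt u\,zg-2\int\eta\eta_r(v_t-c')w_r.
\]
The last two integrals extend over $B_2\setminus B_1$, where $uz^2\ls\delta$ by Lemma \ref{lem:ann}. The same lemma and Young's inequality therefore give $c_1=c_1(n)$ with
\begin{equation}\label{E1}
 E'\le-\tfrac12\delta P+c_1\delta.
\end{equation}

\emph{Step 2: Comparison of $E$ with $P$.} By Poincar\'e's inequality and \eqref{poh},
\[
 K(1)\ls D+\delta^2+\alpha^2\int_{B_1}|\na w|^2\ls\delta P+\alpha^2K(1).
\]
If $r_\star$ is small, then the last term can be absorbed. Lemmas \ref{lem:poh} and \ref{lem:nc} now yield, for $0<s\le1$,
\begin{equation}\label{E2}
 K(1)+s^nu(s)+s^nw_r^2(s)+\int_{B_1}|\na w|^2\ls\delta P,\qquad m(s)\ls\delta\min\{1,s^\beta P\}.
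\end{equation}
Since $\int_{B_1}u\ln\frac1{|x|}=\int_0^1m(s)\frac{ds}s$, it follows that
\[
 -\delta|B_1|\le\int_{B_1}\Big(u\ln\frac u\delta-u\Big)\ls\delta(1+\ln P).
\]
Moreover, inserting $u=f-\Delta w$ shows that
\[
 \int_{B_1}\Big(\frac12|\na w|^2-uw\Big)=-\frac12\int_{B_1}|\na w|^2-\int_{B_1}fw+\omega_nw(1)w_r(1).
\]
Here $|w(1)w_r(1)|\ls\delta P^{\frac12}$, and Nash's inequality gives
\[
 \|w\|_{L^2(B_1)}\ls\|\na w\|_{L^2(B_1)}^{\frac n{n+2}}\|w\|_{L^1(B_1)}^{\frac2{n+2}}+\|w\|_{L^1(B_1)}\ls\delta^{\frac12}P^{\frac n{2(n+2)}}.
\]
The contribution of $B_2\setminus B_1$ to $E$ is $O(\delta)$ by Lemma \ref{lem:ann}. Altogether, with some $c_2=c_2(n)$,
\begin{equation}\label{E3}
 -c_2\delta P\le E\le c_2\delta P^{\frac{n+1}{n+2}}.
\end{equation}

\emph{Step 3: Control of the dissipation.} Whenever $E\le-2c_2(c_1+1)\delta$, \eqref{E1} and \eqref{E3} imply $E'\le-\delta$. If this happened once, we would have $E\to-\infty$ and thus $D\to\infty$, contrary to Lemma \ref{lem:diss}. Hence $-E\ls\delta$ for all $t\ge2$. On the other hand, $y:=E/\delta$ satisfies
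\[
 y'\le-\tfrac12(y_+/c_2)^{\frac{n+2}{n+1}}+c_1.
\]
As the exponent exceeds $1$, we get $y\ls1$ for $t\ge3$, regardless of $y(2)$. Integrating \eqref{E1}, we conclude that
\begin{equation}\label{E4}
 \int_t^{t+2}P\ls1\qquad\mbox{for all }t\ge3.
\end{equation}

\emph{Step 4: The drift.} Let $s_0:=\delta^{\frac1{2n}}$. By \eqref{poh} and \eqref{E2}, $|j(s)|\ls s_0^\beta\delta P$ for $s\le s_0$, while for $s_0\le s\le1$,
\[
 |j(s)-j(s_0)|\le m(1)\max_{[s_0,1]}|w_r|\ls\delta s_0^{-\frac n2}(\delta P)^{\frac12}\le\delta^{\frac54}P.
\]
Thus $|j|\ls\delta^{1+\frac\beta{2n}}P$ on $[0,1]$. After averaging over rotations we may assume that $\phi$ is radial. Then $\int u\na v\cdot\na\phi=-\int_0^1(\phi_s/s)_s\,j(s)ds$, and \eqref{drift} follows from \eqref{E4}.
\end{proof}

The cross-diffusive term is thus of higher order than the solution itself, which permits a comparison with a linear system. The scheme is that of Lin's proof \cite{Lin} of partial regularity for the Navier--Stokes equations.

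\begin{lem}\label{lem:decay}
There are $\theta\in(0,\frac16]$, $\delta_0\in(0,1]$ and $r_0\in(0,1]$, depending only on $n$, such that if \eqref{H} holds with $\delta\le\delta_0$ and $r\le r_0$, then
\[
 \Phi(\theta r,t)\le\theta\delta\qquad\mbox{for all }t\ge T+4r^2.
\]
\end{lem}
\begin{proof}
Fix $\theta\le\frac16$, and suppose that no such $\delta_0$ and $r_0$ exist. We then have rescaled solutions $(u_k,v_k)$ with $\delta_k\to0$ and $\alpha_k\to0$, each violating the conclusion at some rescaled time $\ge4$. We shift this time to $0$ and consider, on $B_1\times[-1,1]$,
\[
 \tilde u_k:=\frac{u_k}{\delta_k},\qquad \tilde h_k:=\frac{\alpha_kv_k}{\delta_k},\qquad \tilde w_k:=\frac{v_k-c_k(0)}{\delta_k}.
\]
At $t=0$ these satisfy
\begin{equation}\label{contra}
 \theta^{2-n}\int_{B_{3\theta}}(\tilde u_k+\tilde h_k)+\theta^{-n}\inf_c\int_{B_{3\theta}}|\tilde w_k-c|>\theta.
\end{equation}
The first two functions are nonnegative with integrals at most $1$, and $\|\tilde w_k\|_{W^{1,1}(B_1)}\ls1$ by Lemma \ref{lem:ann}. By their equations and \eqref{drift}, their integrals against a test function are uniformly Lipschitz in $t$, up to an error tending to zero uniformly. Along a subsequence, $\tilde u_k$ and $\tilde h_k$ therefore converge as measures on $B_1$, and $\tilde w_k$ converges in $L^1(B_1)$, for every $t$. The limits are radial and weakly continuous in $t$, and by \eqref{drift} they solve
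\[
 \tilde u_t=\Delta\tilde u,\qquad\tilde h_t=\Delta\tilde h,\qquad\tilde w_t=\Delta\tilde w+\tilde u-\tilde h
\]
in the sense of distributions. Interior estimates give $\tilde u+\tilde h+|D^2\tilde w|\ls1$ in $\overline B_{1/2}\times\{0\}$, and $\na\tilde w(0,0)=0$ by symmetry. The limit superior of the left-hand side of \eqref{contra} is hence at most $c(n)\theta^2$, which is impossible if $\theta<1/c(n)$.
\end{proof}

Iterating this, we arrive at the announced regularity criterion.

\begin{cor}\label{cor:reg}
If \eqref{H} holds with $\delta=\delta_0$ and some $r\le r_0$, then
\begin{equation}\label{decay}
 \Phi(s,t)\ls\frac sr\qquad\mbox{for all }s\in(0,r]\mbox{ and }t\ge T+5,
\end{equation}
and $u$ is bounded in $\Om\times(0,\infty)$.
\end{cor}
\begin{proof}
As $4\sum_{i\ge0}\theta^{2i}\le5$, Lemma \ref{lem:decay} gives $\Phi(\theta^ir,t)\le\theta^i\delta_0$ for all $i\ge0$ and $t\ge T+5$, which implies \eqref{decay}. Lemma \ref{lem:ann}, used at each sufficiently small radius $s$, shows that $s^2u(s,t)\ls\frac sr$ for $t\ge T+7$. Together with Corollary \ref{cor:out}, this yields $u\le C|x|^{-1}$ in $\Om\times(0,\infty)$. Thus $\|u(\cdot,t)\|_{L^p(\Om)}$ is bounded for every $p<n$. A bound of this kind for one $p>\frac n2$ implies boundedness of $u$ \cite[Lemma 3.2]{BBTW}.
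\end{proof}

\section{Stationary states. Proof of Theorem \ref{theo1}}\label{sect5}
From now on we write
\[
 U_\infty(r):=\frac{2(n-2)}{r^2},\qquad N(y):=e^y-1-y.
\]
We first describe $\M$. The fixed point construction below is that of \cite{BCF}; we add analytic dependence on $\lambda$, and the behaviour of the mass as $\lambda\to0$.

\begin{lem}\label{lem:sing}
The set $\M$ is infinite and has only finitely many elements in each bounded interval. Every singular steady state satisfies $\inf V>0$, and $\hat V:=\ln(U/U_\infty)$ fulfils $\pa_r^i\hat V=O(r^{1-i})$ as $r\to0$ for $i\in\{0,1,2\}$.
\end{lem}
\begin{proof}
Consider radial solutions of
\begin{equation}\label{Z}
 \Delta Z+e^Z=a+bZ\quad\mbox{for }r>0,\qquad Z-\ln U_\infty\to0\quad\mbox{as }r\to0.
\end{equation}
As a function of $\tau=\ln r$, the difference $y:=Z-\ln U_\infty$ satisfies
\[
 y''+(n-2)y'+2(n-2)y=-2(n-2)N(y)+e^{2\tau}\big\{a+b(y-2\tau+\ln(2n-4))\big\}.
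\]
Both characteristic roots have negative real part. Thus \eqref{Z} says that $y$ tends to $0$ at $-\infty$ and is the convolution of the right-hand side with an exponentially decaying kernel supported in $[0,\infty)$. If $-\tau_0$ is large, this defines a contraction on a small ball of $L^\infty((-\infty,\tau_0))$, uniformly for $(a,b)$ in bounded subsets of $\mathbb{C}^2$. Hence there is exactly one solution $Z_{a,b}$, it is analytic in $(a,b)$, and $|y|+|y'|+|y''|=O(e^\tau)$. For real $a$ and $b$ the function
\begin{equation}\label{odeen}
 \tfrac12Z_r^2+e^Z-aZ-\tfrac b2Z^2
\end{equation}
is nonincreasing in $r$, so that the solution extends to all $r>0$.

Singular steady states are given by $\ln U=Z_{-\ln\lambda,1}$, subject to the condition $\pa_rZ_{-\ln\lambda,1}(R)=0$. This proves the statement on $\hat V$. At a minimum point of $V$ in $(0,R]$ we have $V\ge U>0$. For $\lambda>\frac1e$ we have $\lambda e^V>V$ and hence $V_r<0$, so the boundary condition fails. By analyticity, the admissible $\lambda$ form a subset of $(0,\frac1e]$ which can accumulate only at $0$. By \cite{BCF} this set is infinite, and it remains to show that $\io U\to\infty$ as $\lambda\to0$.

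Write $\lambda=Le^{-L}$ with $L\to\infty$. Then $Z(s):=V(s/\sqrt L)-L$ equals $Z_{1,1/L}$. Its data at $s=1$ are bounded, so that \eqref{odeen} is bounded from above on $[1,\infty)$, uniformly for large $L$. Since $-Z-\frac{Z^2}{2L}\ge\frac{|Z|}2$ for $-L\le Z\le0$, it follows that $Z$ cannot reach $-L$, and then that $Z\ge-C$ on $[1,\infty)$. Thus $U=Le^Z\ge Le^{-C}$ for $r\ge L^{-1/2}$.
\end{proof}

Next we identify the possible limits of a global solution. The compactness part of the following is essentially \cite[Lemma 3.3]{LZ}.

\begin{lem}\label{lem:lim}
Let $T_{max}=\infty$, $t_k\to\infty$ and $\D(t_k)\to0$. Then a subsequence of $(u(\cdot,t_k),v(\cdot,t_k))$ converges in $L^1(\Om)\times L^2(\Om)$ either to a classical radial steady state of \eqref{0} or to a singular steady state.
\end{lem}
\begin{proof}
We use Lemma \ref{lem:poh} with $w=v$ and $f=v_t+v$. By \eqref{poh} for $r=R$, Ehrling's lemma and the $L^1$ bound for $v$, the sequence $v(\cdot,t_k)$ is bounded in $W^{1,2}(\Om)$. Hence $K(R)$ is bounded, $m(r)\le Cr$, and $r^n(u+v_r^2)\le C$. Along a subsequence, $v(\cdot,t_k)\to V\ge0$ in $L^2(\Om)$ and, by the resulting $W^{2,2}$ bounds on annuli, in $C^1_{loc}((0,R])$. Since $(\sqrt ue^{-v/2})_r=\frac12ge^{-v/2}\to0$ in $L^2(\Om)$, we may assume that $u(\cdot,t_k)\to U=\lambda e^V$ locally uniformly in $(0,R]$. As $m(r)\le Cr$, this convergence also holds in $L^1(\Om)$. So $\lambda>0$, and \eqref{stat} holds.

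The relations \eqref{gauss} and \eqref{morrey} and the pointwise bounds in \eqref{poh} pass to the limit, with $f=V$ and $K(r)=\int_{B_r}V^2\le\frac2\lambda m(r)$. Therefore $m(r)=O(r^{n-2})$, and $r^2U$ and $rV_r$ are bounded. As a function of $\tau=\ln r$, $y:=\ln(U/U_\infty)$ is thus bounded from above and has a bounded derivative, and
\[
 y''+(n-2)y'+2(n-2)(e^y-1)=r^2V=O(e^\tau).
\]
Consequently $H:=\frac12y'^2+2(n-2)N(y)$ satisfies $H'=-(n-2)y'^2+O(e^\tau)$, and has a limit in $[0,\infty]$ as $\tau\to-\infty$.

If this limit is finite, then $y$ is bounded and $y'$ is square integrable near $-\infty$. Every limit of translates of $y$ is then a constant solution of the autonomous equation. Hence $y\to0$, and $(U,V)$ is a singular steady state. If the limit is infinite, then $y\to-\infty$, that is, $r^2U\to0$. By \eqref{gauss} we successively obtain $rV_r\to0$, then $U=O(r^{-1/2})$, and then $V_r=O(r^{1/2})$. So $V$ is bounded, and solves \eqref{stat} classically in all of $\bom$.
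\end{proof}

These two lemmas and the regularity criterion now yield our first main result.

\begin{proof}[Proof of Theorem \ref{theo1}]
The statement on $\M$ is contained in Lemma \ref{lem:sing}. Let the solution be global, and let $\mathcal S$ be the set of all limits occurring in Lemma \ref{lem:lim}. By Lemma \ref{lem:diss} and a diagonal argument, $\mathcal S$ is nonempty and compact in $L^1(\Om)\times L^2(\Om)$. Assuming that it contains no singular steady state, we must show that $u$ is bounded.

For a classical steady state, $\Phi(r)\to0$ as $r\to0$. Each element of $\mathcal S$ thus has a neighbourhood on which $\Phi(r)<\delta_0$ for some $r\le\min\{r_0,\frac R3\}$. Steady states being global solutions, \eqref{decay} applies to all elements of $\mathcal S$ in this neighbourhood. By compactness there is hence $r_1\le\min\{r_0,\frac R3\}$ such that $\Phi(r_1)\le\frac{\delta_0}2$ throughout $\mathcal S$.

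Now let $t_k\to\infty$ be arbitrary. We choose $s_k\in[t_k,t_k+1]$ with $\D(s_k)\to0$, and may assume that $(u,v)(\cdot,s_k)$ converges to some $(U,V)\in\mathcal S$. For $\phi\in C^1(\bom)$,
\begin{gather*}
 \|v(\cdot,t_k)-v(\cdot,s_k)\|_{L^2(\Om)}^2\le\int_{t_k}^\infty\D,\\
 \Big|\io\big(u(\cdot,t_k)-u(\cdot,s_k)\big)\phi\Big|^2\le\|\na\phi\|_{L^\infty(\Om)}^2\io u_0\cdot\int_{t_k}^\infty\D.
\end{gather*}
So $v(\cdot,t_k)\to V$ in $L^2(\Om)$, and $u(\cdot,t_k)\to U$ as measures. It follows that $\limsup_{t\to\infty}\Phi(r_1,t)\le\frac{\delta_0}2$, and Corollary \ref{cor:reg} shows that $u$ is bounded.
\end{proof}

\section{The case $n\ge11$. Proof of Theorem \ref{theo2}}\label{sect6}
We fix $n\ge11$ and a singular steady state $(U,V)$. Constants implicit in $\ls$ may from now on depend on this state and on the objects chosen below, but not on time or on the time intervals considered. The radial solutions of $\Delta\vp+U_\infty\vp=0$ are spanned by $r^{-\gamma}$ and $r^{-\gamma_+}$, where
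\[
 \gamma:=\frac{n-2-\sqrt{(n-2)(n-10)}}2\in(2,3],\qquad\gamma_+:=n-2-\gamma\ge\gamma+3.
\]
Also, $2(n-2)$ is strictly smaller than the Hardy constant $\frac{(n-2)^2}4$.

In terms of $z:=\ln u-v$, the equations in \eqref{0} read $\cN(z,v)=0$, with Neumann conditions for $z$ and $v$, where
\[
 \cN(z,v):=\Big((z+v)_t-\Delta z-\na(z+v)\cdot\na z,\quad v_t-\Delta v+v-e^{z+v}\Big).
\]
The linearization at $(\ln\lambda,V)$, for a radial perturbation $X=(\zeta,\vp)$, is
\begin{equation}\label{lin}
 U(\zeta+\vp)_t=\na\cdot(U\na\zeta),\qquad\vp_t=\Delta\vp-\vp+U(\zeta+\vp),\qquad\zeta_r(R)=\vp_r(R)=0.
\end{equation}
To exhibit its symmetric structure, for radial pairs with components in $L^2(\Om;Udx)$ we let
\[
 m_X(r):=\int_0^rs^{n-1}U(\zeta+\vp)ds,\qquad
 \langle X,\tilde X\rangle:=\int_0^R\frac{m_Xm_{\tilde X}}{r^{n-1}U}dr+\int_0^Rr^{n-1}\vp\tilde\vp\,dr,
\]
noting that $|m_X(r)|\ls r^{\frac{n-2}2}\|X\|_{L^2(Udx)}$. Let $\V$ be the Hilbert space of those pairs with $\vp\in W^{1,2}(\Om)$ and $m_X(R)=0$, and on $\V$ define
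\begin{align*}
 Q(X,\tilde X)&:=\int_0^Rr^{n-1}\big(U\zeta\tilde\zeta+\vp_r\tilde\vp_r+\vp\tilde\vp-U\vp\tilde\vp\big)dr\\
 &\phantom{:}=\int_0^R\zeta\,(m_{\tilde X})_r\,dr+\int_0^Rr^{n-1}\big(\vp_r\tilde\vp_r+\vp\tilde\vp-U(\zeta+\vp)\tilde\vp\big)dr.
\end{align*}
By Hardy's inequality, $Q+C\langle\cdot,\cdot\rangle$ is an equivalent scalar product on $\V$ for large $C$. The form $\langle\cdot,\cdot\rangle$ is positive definite and compact on $\V$. There is thus a complete sequence $(X_j)_{j\ge1}$ in $\V$, orthonormal for $\langle\cdot,\cdot\rangle$, with
\[
 Q(X_j,\cdot)=\mu_j\langle X_j,\cdot\rangle,\qquad\mu_1\le\mu_2\le\dots\to\infty.
\]
We put $\pi_0(X):=m_X(R)$ and $\pi_j(X):=\langle X,X_j\rangle$ for $j\ge1$. For $X,\tilde X\in\V$ we write $AX=\tilde X$ if $Q(X,\cdot)=\langle\tilde X,\cdot\rangle$. By the second formula for $Q$, this means that
\begin{equation}\label{A}
 r^{n-1}U\zeta_r=-m_{\tilde X},\qquad-\Delta\vp+\vp-U(\zeta+\vp)=\tilde\vp,\qquad\vp_r(R)=0.
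\end{equation}

Matching with a smooth core requires a decaying mode which behaves like $r^{-\gamma}$ at the origin. Not every eigenfunction does so, as the example $(\zeta,\vp)\equiv(-1,1)$ shows, but at least one does.

\begin{lem}\label{lem:eig}
There is an eigenfunction $(\zeta_\star,\vp_\star)$ with eigenvalue $\mu>0$ such that $\hat\vp:=\vp_\star-r^{-\gamma}$ satisfies
\begin{equation}\label{eig}
 |\pa_r^i\zeta_\star|+|\pa_r^i\hat\vp|\ls r^{1-\gamma-i}\qquad\mbox{for }i\in\{0,1,2\}.
\end{equation}
\end{lem}
\begin{proof}
Let $AX=\tilde X$ with $X,\tilde X\in\V$. The radial Sobolev inequality and the first equation in \eqref{A} give $|X|\ls r^{-\frac{n-2}2}(\|X\|_\V+\|\tilde X\|_\V)$. Suppose that $|X|+|\tilde X|\le Lr^{-b}$ with some $b\in[\gamma,\frac{n-2}2]$. Then \eqref{A} yields $|\zeta|+r|\zeta_r|\ls Lr^{2-b}$. Since $U-U_\infty=O(r^{-1})$, the function $k:=\Delta\vp+U_\infty\vp$ thus satisfies $|k|\ls Lr^{-1-b}$. We integrate
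\[
 \big(r^{n-1-2\gamma}(r^\gamma\vp)_r\big)_r=r^{n-1-\gamma}k
\]
from $0$. The constant of integration vanishes, for otherwise $\vp$ would grow like $r^{-\gamma_+}$. Hence
\begin{equation}\label{boot}
 |(r^\gamma\vp)_r|\ls Lr^{\gamma-b},\qquad\mbox{and so}\qquad|X|\ls Lr^{-\max\{\gamma,b-\frac12\}}.
\end{equation}
If $A^iX\in\V$ for all $i\le n$, then repeated use of \eqref{boot} bounds both $X$ and $AX$ by multiples of $r^{-\gamma}$. One more application, with $b=\gamma$, shows that $\ell(X):=\lim_{r\to0}r^\gamma\vp$ exists and that
\begin{equation}\label{ell}
 |\ell(X)|\ls\sum_{i=0}^n\|A^iX\|_\V.
\end{equation}
It also gives \eqref{eig} for every eigenfunction with $\ell=1$, the second derivatives being read off from \eqref{A}. It remains to find $j$ with $\mu_j>0$ and $\ell(X_j)\ne0$.

On a short interval $(0,r_1]$, we solve the differential equations in \eqref{A} with $\tilde X=X$ through
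\begin{align*}
 \zeta(r)&=\int_r^{r_1}\frac{m_X}{s^{n-1}U}ds,\\
 r^\gamma\vp(r)&=1+\int_0^rs^{2\gamma+1-n}\int_0^s\tau^{n-1-\gamma}\big((U_\infty-U)\vp-U\zeta\big)d\tau ds.
\end{align*}
This is possible because the linear part has norm $O(r_1)$ with respect to $\sup(r^{\gamma-1}|\zeta|+r^\gamma|\vp|)$. Now $A$ acts on $(m_X,\vp)$ as a differential operator. Multiplying these two functions by a cut-off, we hence obtain $X^\circ$ such that $\ell(X^\circ)=1$, and such that each $A^iX^\circ$ belongs to $\V$ and equals $X^\circ$ near the origin. Then
\[
 X:=\prod_{\mu_j\le0}(A-\mu_j)X^\circ
\]
satisfies $\ell(X)=\prod_{\mu_j\le0}(1-\mu_j)\ne0$, and $\pi_j(X)=0$ whenever $\mu_j\le0$. The eigenfunction expansion of $X$ converges in the norm on the right of \eqref{ell}. Therefore $0\ne\ell(X)=\sum_{\mu_j>0}\pi_j(X)\ell(X_j)$.
\end{proof}

The core is provided by the Liouville equation. For $n\ge11$ there is a smooth radial solution $\xi$ of $\Delta\xi+e^\xi=0$ in $\R^n$ such that $W:=\xi-\ln U_\infty$ is negative and $W(s)=-s^{-\gamma}+o(s^{-\gamma})$ as $s\to\infty$ (\cite{Tel}; see also \cite[Section 3]{NS}). The remainder $\hat W:=W+s^{-\gamma}$ solves
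\begin{equation}\label{What}
 \Delta\hat W+U_\infty\hat W=-U_\infty N(W).
\end{equation}
Since $\min\{2\gamma,\gamma_+\}>\gamma+1$, variation of constants gives $\pa_s^i\hat W=O(s^{-\gamma-1-i})$ as $s\to\infty$ for $i\le2$.

We set
\[
 \eps=\eps(t):=e^{-\mu t/\gamma},\qquad\rho:=\eps+r,
\]
so that $\eps^\gamma(\zeta_\star,\vp_\star)$ solves \eqref{lin}. This choice of scale follows the matching principle used for scalar equations in \cite{DGLV}. Let $\chi$ and $\psi$ be smooth, with $\chi=0$ on $[0,1]$, $\chi=1$ on $[2,\infty)$, $\psi=1$ on $[0,\frac R2]$ and $\psi=0$ near $R$. For $t$ so large that $\eps<\min\{1,\frac R4\}$, define
\begin{align*}
 \bar z&:=\ln\lambda-\chi(r/\eps)\,\eps^\gamma\zeta_\star,\\
 \bar v&:=\begin{cases}
 \xi(r/\eps)-2\ln\eps-\ln\lambda+\chi(r/\eps)\big(\hat V-\eps^\gamma\hat\vp\big),&r\le\frac R2,\\
 V-\eps^\gamma\vp_\star+\psi(r)\hat W(r/\eps),&r\ge2\eps,
 \end{cases}
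\end{align*}
and $\bar u:=e^{\bar z+\bar v}$. The two formulas for $\bar v$ agree where both apply, the Neumann conditions hold, and
\begin{equation}\label{coef}
 |\ln(\rho^2\bar u)|+\rho|\na\bar v|\ls1,\qquad|\bar z-\ln\lambda|+\rho|\na\bar z|\ls\eps.
\end{equation}
This pair is an approximate solution in the following sense.

\begin{lem}\label{lem:err}
We have $|\cN(\bar z,\bar v)|\ls\eps^{\gamma+1}\rho^{-\gamma-2}$.
\end{lem}
\begin{proof}
For $r\le2\eps$, the terms containing $\chi$ are $O(\eps)$, and their $i$-th spatial derivatives are $O(\eps^{1-i})$. Moreover, $|\bar v|\ls1+|\ln\eps|$, and all time derivatives are bounded. Since $\Delta\xi+e^\xi=0$, we get $|\cN|\ls\eps^{-1}$, as claimed.

For $r\ge2\eps$, let $h:=\psi\hat W(r/\eps)$ and $y:=h-\eps^\gamma(\zeta_\star+\vp_\star)$. By \eqref{stat} and \eqref{lin},
\[
 \cN(\bar z,\bar v)=\Big(h_t+\eps^\gamma\na y\cdot\na\zeta_\star,\quad h_t-\Delta h+h-Uh-UN(y)\Big).
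\]
Here $|h|+|h_t|\ls(\eps/r)^{\gamma+1}$ and $|y|+r|\na y|+\eps^\gamma|\na\zeta_\star|\ls(\eps/r)^\gamma$. This settles the first component, and also the second one for $r\ge\frac R2$. For $2\eps\le r\le\frac R2$, by \eqref{What} the second component equals
\[
 h_t+h-(U-U_\infty)\big(h+N(y)\big)+U_\infty\big(N(W(r/\eps))-N(y)\big).
\]
Since $|U-U_\infty|\ls r^{-1}$ and $|y-W(r/\eps)|=\eps^\gamma|\zeta_\star+\hat\vp|\ls r(\eps/r)^\gamma$, this is $O(r^{-1}(\eps/r)^{\gamma+1})$.
\end{proof}

To correct the error we must invert the linearization of $\cN$ at $(\bar z,\bar v)$, which is given by
\begin{align*}
 \cL_1X&:=(\zeta+\vp)_t-\Delta\zeta-\na(\bar z+\bar v)\cdot\na\zeta-\na\bar z\cdot\na(\zeta+\vp),\\
 \cL_2X&:=\vp_t-\Delta\vp+\vp-\bar u(\zeta+\vp).
\end{align*}
We fix $\sigma\in(\gamma,\gamma+\frac12)$ such that $\bar\mu:=\mu\sigma/\gamma$ is not an eigenvalue, and note that
\begin{equation}\label{sigma}
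 \eps^\sigma=e^{-\bar\mu t},\qquad\gamma<\sigma<\gamma_+,\qquad2\sigma<7\le n-4.
\end{equation}
For radial functions on $\Om\times(t_0,T)$ we use the norms
\[
 \|X\|:=\sup\,(\rho/\eps)^\sigma\big(|X|+\rho|\na X|\big),\qquad\|G\|_*:=\sup\,(\rho/\eps)^\sigma\rho^2|G|.
\]
Lemma \ref{lem:err} implies that
\begin{equation}\label{err}
 \|\cN(\bar z,\bar v)\|_*\ls\eps(t_0)^{\frac12}.
\end{equation}
As in elliptic gluing theory \cite{MP}, a uniform estimate for $\cL$ will follow from the absence of solutions to its limit problems. We first treat those which arise near the origin. Let $U_{[d]}:=d^{-2}e^{\xi(r/d)}$ for $d\in(0,1]$, and $U_{[0]}:=U_\infty$.

\begin{lem}\label{lem:liou}
Let $d\in[0,1]$, and let $X=(\zeta,\vp)$ be a radial solution of
\begin{equation}\label{inner}
 U_{[d]}(\zeta+\vp)_t=\na\cdot(U_{[d]}\na\zeta),\qquad\vp_t=\Delta\vp+U_{[d]}(\zeta+\vp)
\end{equation}
for $t\le0$, in $\R^n$ if $d>0$ and in $\R^n\setminus\{0\}$ if $d=0$. If $|X|+(d+r)|\na X|\le C(d+r)^{-\sigma}$, then $X\equiv0$.
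\end{lem}
\begin{proof}
It suffices to treat one-sided mollifications of $X$ in time, so we may assume that every $\pa_t^kX$ satisfies a bound of the same form. Interior estimates on cylinders of radius $\frac r2$, applied alternately to the equations for $\vp$ and $\zeta$, show that $|\pa_t^kX|+r|\na\pa_t^kX|\le C_kr^{-\sigma-2k}$ for $r\ge1$.

Write $(\zeta,\vp)$ for the components of $\pa_t^nX$ for the moment. The function
\[
 q(t):=\int_{\R^n}\big(U_{[d]}\zeta^2+|\na\vp|^2-U_{[d]}\vp^2\big)
\]
is bounded. By $U_{[d]}\le U_\infty$ and Hardy's inequality, it is positive unless $(\zeta,\vp)(\cdot,t)\equiv0$. Integrating by parts, which produces no terms at the origin because $2\sigma<n-4$, we find
\[
 q'=-2\int_{\R^n}\big(U_{[d]}|\na\zeta|^2+\vp_t^2\big),\qquad
 q=\int_{\R^n}\big(U_{[d]}\zeta^2+U_{[d]}\zeta\vp-\vp\vp_t\big).
\]
Choose $t_k\to-\infty$ with $q'(t_k)\to0$. Every locally uniform limit of $\zeta(\cdot,t_k)$ is constant and decays at infinity, so it vanishes. By dominated convergence, $q(t_k)\to0$. As $q$ is nonincreasing, $q\equiv0$ and hence $\pa_t^nX\equiv0$.

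Being a bounded polynomial in $t$, $X$ is therefore stationary. For its first component, $r^{n-1}U_{[d]}\zeta_r$ is constant and tends to $0$ as $r\to0$, so that $\zeta\equiv0$. Then $\Delta\vp+U_{[d]}\vp=0$. If $d>0$, then $\vp$ is a multiple of $2+s\xi'(s)=sW'(s)\sim\gamma s^{-\gamma}$, where $s=r/d$. If $d=0$, it is a combination of $r^{-\gamma}$ and $r^{-\gamma_+}$. In both cases $\gamma<\sigma<\gamma_+$ forces $\vp\equiv0$.
\end{proof}

The remaining limit problem is \eqref{lin}. It has finitely many modes which decay more slowly than $e^{-\bar\mu t}$, and we remove these by adjusting the initial data. Let $J$ be such that $\mu_J<\bar\mu<\mu_{J+1}$. The functionals $\pi_0,\dots,\pi_J$ are continuous and linearly independent on the radial pairs in $L^2(Udx)$. By density, there is a $(J+1)$-dimensional space $\mathcal E$ of smooth radial pairs, compactly supported in $\Om\setminus\{0\}$, on which $\Pi:=(\pi_0,\dots,\pi_J)$ is injective.

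\begin{lem}\label{lem:lin}
For all sufficiently large $t_0$, all $T\in(t_0,\infty)$ and all bounded radial $G$, the problem
\begin{equation}\label{LP}
 \cL X=G\ \mbox{ in }\Om\times(t_0,T),\qquad\frac{\pa X}{\pa\nu}=0\ \mbox{ on }\pa\Om,\qquad X(\cdot,t_0)\in\mathcal E,\qquad\Pi X(\cdot,T)=0
\end{equation}
has a unique radial solution in $\bigcap_{p<\infty}W^{2,1}_p$, and $\|X\|\ls\|G\|_*$.
\end{lem}
\begin{proof}
The principal part of $\cL$ is triangular. Scalar $L^p$ theory, applied first to $\vp$ and then to $\zeta$, thus provides local $W^{2,1}_p$ estimates and unique solvability for prescribed initial data in $\mathcal E$. Once the estimate is known, the map $\mathcal E\ni X(\cdot,t_0)\mapsto\Pi X(\cdot,T)\in\R^{J+1}$ belonging to $G=0$ is injective, hence bijective, and unique solvability of \eqref{LP} follows.

To prove the estimate, let $\|X\|_0:=\sup\,(\rho/\eps)^\sigma|X|$. Since $\mathcal E$ is finite-dimensional, $\|X(\cdot,t_0)\|_{C^2(\bom)}\ls\eps(t_0)^\sigma\|X\|_0$. By \eqref{coef}, local estimates on cylinders of radius comparable to $\rho$ yield
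\[
 \|X\|\ls\|X\|_0+\|G\|_*,
\]
along with the local compactness used below. If the claim were false, there would hence be solutions $X^k$ on $(t_0^k,T^k)$ with $t_0^k\to\infty$, $\|X^k\|_0=1$, $\|X^k\|\ls1$ and $\|G^k\|_*\to0$. Pick points $(x_k,t_k)$ at which $(\rho/\eps)^\sigma|X^k|\ge\frac12$, and let $\eps_k$ and $\rho_k$ be the values of $\eps$ and $\rho$ there. After passing to a subsequence, one of two cases occurs.

\emph{Case 1: $\rho_k\to0$ and $\eps_k/\rho_k\to d\in[0,1]$.} Consider $(\rho_k/\eps_k)^\sigma X^k(\rho_kx,t_k+\rho_k^2t)$ for $t\le0$. The elements of $\mathcal E$ vanish in a fixed neighbourhood of the origin, so on bounded sets we may extend these functions, and the right-hand sides, by zero before the initial time. By the first formula for $\bar v$ and by \eqref{coef}, the rescaled coefficients converge to those of \eqref{inner}. A subsequence thus converges locally uniformly to a solution as in Lemma \ref{lem:liou} which does not vanish at $|x|=1-d$, $t=0$. This is impossible.

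\emph{Case 2: $\inf\rho_k>0$.} Let $t_0^k-t_k\to t_-\in[-\infty,0]$ and $T^k-t_k\to t_+\in[0,\infty]$. A subsequence of $\eps_k^{-\sigma}X^k(x,t_k+t)$ converges to a solution $X$ of \eqref{lin} on $(t_-,t_+)$ with $X(\cdot,0)\not\equiv0$ and
\begin{equation}\label{outer}
 |X|+r|\na X|\ls e^{-\bar\mu t}r^{-\sigma}.
\end{equation}
The convergence holds up to finite endpoints, and by dominated convergence also in $L^2(Udx)$. So $X(\cdot,t_-)\in\mathcal E$ if $t_-$ is finite, and $\Pi X(\cdot,t_+)=0$ if $t_+$ is finite.

By \eqref{sigma} and \eqref{outer} there is no flux at the origin, so that $\pa_tm_X=r^{n-1}U\zeta_r$. Hence $\pi_0(X)$ is constant. It vanishes, by the condition at $t_+$ if $t_+<\infty$, and by \eqref{outer} otherwise. Thus $X(\cdot,t)\in\V$, and integration by parts gives
\[
 \frac d{dt}\pi_j(X)=-Q(X,X_j)=-\mu_j\pi_j(X)\qquad\mbox{for }j\ge1.
\]
For $j\le J$ we have $\mu_j<\bar\mu$, and the same alternative shows that $\pi_j(X)\equiv0$. If $t_-$ is finite, then $X(\cdot,t_-)=0$ by injectivity of $\Pi$ on $\mathcal E$, and all $\pi_j(X)$ vanish. If $t_-=-\infty$, then they vanish for $j>J$ by \eqref{outer}, because $\mu_j>\bar\mu$. By completeness $X\equiv0$, which again is a contradiction.
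\end{proof}

A fixed point argument now produces an exact solution.

\begin{proof}[Proof of Theorem \ref{theo2}]
The equation $\cN(\bar z+\zeta,\bar v+\vp)=0$ is equivalent to
\[
 \cL X=-\cN(\bar z,\bar v)+\mathcal R(X),\qquad\mathcal R(X):=\big(\na(\zeta+\vp)\cdot\na\zeta,\ \bar uN(\zeta+\vp)\big).
\]
By \eqref{coef} and $\eps\le\rho$,
\[
 \|\mathcal R(X)-\mathcal R(\tilde X)\|_*\ls(\|X\|+\|\tilde X\|)\|X-\tilde X\|\qquad\mbox{if }\|X\|\le1\mbox{ and }\|\tilde X\|\le1.
\]
Fix a large $t_0$. For each $T>t_0$, Lemma \ref{lem:lin}, \eqref{err} and the contraction principle give a solution on $(t_0,T)$ with $\|X\|\ls\eps(t_0)^{1/2}$, uniformly in $T$. By local compactness, a subsequence converges as $T\to\infty$ to a solution on $(t_0,\infty)$ with the same bound and with $X(\cdot,t_0)\in\mathcal E$. By Schauder theory,
\[
 u:=\bar ue^{\zeta+\vp},\qquad v:=\bar v+\vp
\]
solve the equations and boundary conditions in \eqref{0} classically for $t>t_0$.

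According to \eqref{coef}, both $\ln u$ and $v$ equal $-2\ln\rho+O(1)$. In particular, $v>0$ wherever $\rho$ lies below some constant independent of $t_0$. Elsewhere $v$ is uniformly close to $V\ge\inf V>0$ if $t_0$ is large. Hence $(u,v)(\cdot,t_0)$ satisfies \eqref{init}, and after a shift in time \eqref{rate} holds with $\kappa:=\mu/\gamma$. The second formula for $\bar v$ and the bound on $\|X\|$ show that $(u,v)\to(U,V)$ in $C^1_{loc}(\bom\setminus\{0\})$. By \eqref{rate} and dominated convergence, the conserved mass equals $\io U$. The final assertion follows upon combining this with Theorem \ref{theo1}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AS} D.G.~Aronson, J.~Serrin: Local behavior of solutions of quasilinear parabolic equations. Arch. Ration. Mech. Anal. 25 (1967), 81--122.
\bibitem{BBTW} N.~Bellomo, A.~Bellouquid, Y.~Tao, M.~Winkler: Toward a mathematical theory of Keller--Segel models of pattern formation in biological tissues. Math. Models Methods Appl. Sci. 25 (2015), 1663--1763.
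\bibitem{BCF} D.~Bonheure, J.-B.~Casteras, J.~F\"oldes: Singular radial solutions for the Keller--Segel equation in high dimension. J. Math. Pures Appl. 134 (2020), 204--254.
\bibitem{CS} T.~Cie\'slak, C.~Stinner: Finite-time blowup and global-in-time unbounded solutions to a parabolic-parabolic quasilinear Keller--Segel system in higher dimensions. J. Differential Equations 252 (2012), 5832--5851.
\bibitem{CW} F.~Colasuonno, M.~Winkler: Stability vs.\ instability of singular steady states in the parabolic-elliptic Keller--Segel system on $\R^n$. arXiv:2309.15633.
\bibitem{DGLV} J.W.~Dold, V.A.~Galaktionov, A.A.~Lacey, J.L.~V\'azquez: Rate of approach to a singular steady state in quasilinear reaction-diffusion equations. Ann. Scuola Norm. Sup. Pisa Cl. Sci. 26 (1998), 663--687.
\bibitem{FLP} E.~Feireisl, Ph.~Lauren\c{c}ot, H.~Petzeltov\'a: On convergence to equilibria for the Keller--Segel chemotaxis model. J. Differential Equations 236 (2007), 551--569.
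\bibitem{FS} K.~Fujie, T.~Senba: Global existence and infinite time blow-up of classical solutions to chemotaxis systems of local sensing in higher dimensions. arXiv:2102.12080.
\bibitem{GK} Y.~Giga, R.V.~Kohn: Characterizing blowup using similarity variables. Indiana Univ. Math. J. 36 (1987), 1--40.
\bibitem{KS} E.F.~Keller, L.A.~Segel: Initiation of slime mold aggregation viewed as an instability. J. Theoret. Biol. 26 (1970), 399--415.
\bibitem{LW} J.~Lankeit, M.~Winkler: Radial solutions to a chemotaxis-consumption model involving prescribed signal concentrations on the boundary. Nonlinearity 35 (2022), 719--749.
\bibitem{Lin} F.~Lin: A new proof of the Caffarelli--Kohn--Nirenberg theorem. Comm. Pure Appl. Math. 51 (1998), 241--257.
\bibitem{LZ} K.~Lin, W.~Zhang: Finite-time blow-up criterion for the fully parabolic Keller--Segel system in higher dimension. arXiv:2612.01090.
\bibitem{MP} R.~Mazzeo, F.~Pacard: A construction of singular solutions for a semilinear elliptic equation using asymptotic analysis. J. Differential Geom. 44 (1996), 331--370.
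\bibitem{Miz} N.~Mizoguchi: Criterion on initial energy for finite-time blowup in parabolic-parabolic Keller--Segel system. SIAM J. Math. Anal. 52 (2020), 5840--5864.
\bibitem{NS} Y.~Naito, T.~Senba: Infinite time blow-up of solutions to the classical Keller--Segel model of chemotaxis in higher dimensions. arXiv:2608.29522.
\bibitem{Sen} T.~Senba: Blowup in infinite time of radial solutions for a parabolic-elliptic system in high-dimensional Euclidean spaces. Nonlinear Anal. 70 (2009), 2549--2562.
\bibitem{SS} T.~Senba, T.~Suzuki: Time global solutions to a parabolic-elliptic system modelling chemotaxis. Asymptot. Anal. 32 (2002), 63--89.
\bibitem{Tel} J.I.~Tello: Stability of steady states of the Cauchy problem for the exponential reaction-diffusion equation. J. Math. Anal. Appl. 324 (2006), 381--396.
\bibitem{Win10} M.~Winkler: Aggregation vs.\ global diffusive behavior in the higher-dimensional Keller--Segel model. J. Differential Equations 248 (2010), 2889--2905.
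\bibitem{Win13} M.~Winkler: Finite-time blow-up in the higher-dimensional parabolic-parabolic Keller--Segel system. J. Math. Pures Appl. 100 (2013), 748--767.
\end{thebibliography}
\end{document}
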